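\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\wc}{\rightharpoonup}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Failure of soliton resolution]{Failure of soliton resolution for systems of coupled cubic Schr\"odinger equations on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

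\begin{abstract}
For the system
\[
i\pa_t\Phi_j+\Delta\Phi_j+\sum_{l=1}^k\beta_{jl}|\Phi_l|^2\Phi_j=0\quad\text{in $\R\times\R^3$},\qquad j=1,\dots,k,
\]
we ask whether every global solution bounded in $H^1$ splits asymptotically into solitary waves and a free wave. The answer is no, even along a sequence of times. For two components with positive coefficients, resolution fails at a critical value of the coupling. For three or more components it fails for an open set of positive coupling matrices. For another open set, with coefficients of both signs, we construct a solution that emits no radiation and has a component spreading self-similarly, more slowly than $\sqrt t$. For these systems asymptotic compactness fails as well.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the behaviour as $t\to+\infty$ of finite energy solutions to
\begin{equation}\label{sys2}
\begin{cases}
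i\pa_t\Phi_1+\Delta\Phi_1+\mu_1|\Phi_1|^2\Phi_1+\beta|\Phi_2|^2\Phi_1=0\\
i\pa_t\Phi_2+\Delta\Phi_2+\mu_2|\Phi_2|^2\Phi_2+\beta|\Phi_1|^2\Phi_2=0
\end{cases}\quad\text{in $\R\times\R^3$},
\end{equation}
where $\mu_1,\mu_2,\beta>0$. This is the usual model for a mixture of two attractive condensates. The flow preserves the \emph{masses} $\|\Phi_j\|_2^2$ and the \emph{energy}
\[
E(\Phi)=\frac12\int_{\R^3}|\nabla\Phi|^2-\frac14\sum_{j,l}\beta_{jl}\int_{\R^3}|\Phi_j|^2|\Phi_l|^2,
\]
where $\beta_{jj}=\mu_j$ and $\beta_{12}=\beta_{21}=\beta$. By a \emph{solitary wave} with \emph{profile} $S\in H^1$ we mean a solution $\Phi_j=e^{i\lambda_jt}S_j(x-\mathbf ct)$, with $\lambda_j\in\R$ and $\mathbf c\in\R^3$. The profile may be complex and nonradial. When $\mathbf c=0$ we speak of a \emph{standing wave}. Its profile is a critical point of $E$ at fixed masses, that is, a normalized solution.

Bartsch, Jeanjean and Soave \cite{BJS} found positive normalized solutions for small and for large $\beta$, and proved that those in the second range are unstable. Bartsch, Zhong and Zou \cite{BZZ} showed that existence for all masses is governed by the number
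\begin{equation}\label{tau}
\tau_0:=\inf_{v\in\dot H^1(\R^3)\setminus\{0\}}\frac{\int_{\R^3}|\nabla v|^2}{\int_{\R^3}Q^2v^2}\in(0,1),
\end{equation}
where $Q$ is the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$. The dynamics has been studied below and at the level of the ground state, see \cite{CaPa,FaPa}.

One reason to look for solitary waves is the expectation that, together with free waves, they account for all bounded solutions. This is the soliton resolution conjecture; see \cite{Sof,Tao1,Tao2} for its various forms. We test it in a weak form, which only asks for one sequence of times. Call a solution \emph{bounded} if it exists for all $t\ge0$ and $\sup_{t\ge0}\|\Phi(t)\|_{H^1}<\infty$. We say that a bounded solution \emph{resolves} if there are $t_n\to+\infty$, $\Psi\in H^1$, $J\ge0$, nonzero profiles $S^1,\dots,S^J$ and points $x_n^l$, with $|x_n^l-x_n^{l'}|\to\infty$ for $l\ne l'$, such that
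\begin{equation}\label{resolve}
\Big\|\Phi(t_n)-e^{it_n\Delta}\Psi-\sum_{l=1}^JS^l(\cdot-x_n^l)\Big\|_{H^1}\to0.
\end{equation}
Profiles varying in a compact set, for instance through their phases, are covered by passing to a subsequence.

For the scalar cubic equation on $\R^3$, Tao \cite{Tao1} proved that a bounded radial solution is the sum of a free wave, a localized part, and an error that vanishes in $\dot H^1$. He left open whether the error vanishes in $L^2$. In dimension at least five he obtained a compact attractor \cite{Tao2}. Liu and Soffer \cite{LiSo} described how a non-radiating part could spread. Soffer and Wu \cite{SoWu} produced such behaviour with a prescribed time-dependent potential and asked about purely nonlinear equations; see also the recent preprint \cite{WL}. Negative results on resolution have appeared for critical equations. Chen, Holmer and Shen \cite{CHS} disproved resolution with fixed profiles for the energy-critical wave equation, by a solution that has different limiting shapes along different sequences of times. For the energy-critical Schr\"odinger equation and the mass-critical gKdV equation see \cite{Shape} and \cite{gKdV}.

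System \eqref{sys2} is neither mass-critical nor energy-critical, and it has no potential. Our first result is that resolution can fail nevertheless.

\begin{theorem}\label{thm: two}
Let $\mu_1>0$, $\beta=\tau_0\mu_1$ and $\mu_2\ge\tau_0^2\mu_1$. Then \eqref{sys2} has a bounded solution, with real radial initial datum in $C_c^\infty(\R^3)$, which does not resolve.
\end{theorem}

\begin{remark}
a) The case $\mu_1=\mu_2$ is included. The first component of the solution stays close to a scalar ground state, which we call the \emph{core}. The second one, the \emph{cloud}, has a small gradient, and a fixed amount of its mass is never radiated.

b) When $\beta=\tau_0\mu_1$, the potential created by the core has a zero-energy resonance. Heuristically, a wide cloud then feels a cubic point interaction, which is mass-critical in $\R^3$ \cite{ADFT,CFNT}. A cloud of mass $M$ and width $1/\kappa$ has energy close to
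\[
\frac M2\Big(1-\frac M{M_c}\Big)\kappa^2+\frac{\mu_2}{\pi}M^2\kappa^3|\log\kappa|
\]
for some $M_c>0$. Thus binding requires a positive mass, and we shall prove that every nearby standing wave with a cloud has less energy than the core alone. Escape and binding of the cloud turn out to be disjoint open conditions. A solution that satisfies neither has no solitary wave to converge to.

c) The solutions we find are threshold objects. They say nothing against resolution for generic data, and nothing about the scalar cubic equation. Nor do we exclude that they follow a noncompact family of solitary waves with one frequency tending to zero.
\end{remark}

Theorem \ref{thm: two} needs one exact value of $\beta$. No such tuning is needed for
\begin{equation}\label{sysk}
i\pa_t\Phi_j+\Delta\Phi_j+\sum_{l=1}^k\beta_{jl}|\Phi_l|^2\Phi_j=0,\qquad j=1,\dots,k,
\end{equation}
with $k\ge3$ and a real symmetric matrix $(\beta_{jl})$. The core can now have two components, and the ratio of their masses can be adjusted to produce the resonance. We work near reference matrices satisfying
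\begin{equation}\label{ref}
0<\beta_{11}=\beta_{22}<\beta_{12},\qquad\beta_{13}+\beta_{23}=\tau_0(\beta_{11}+\beta_{12}),\qquad\beta_{13}\ne\beta_{23}.
\end{equation}

\begin{theorem}\label{thm: open}
Let $k\ge3$, and fix a symmetric matrix satisfying \eqref{ref} and $\beta_{33}\ge\tau_0^2(\beta_{11}+\beta_{12})/2$. For every symmetric matrix in a neighbourhood of it, \eqref{sysk} has a bounded solution, with real radial initial datum in $C_c^\infty(\R^3)$, which does not resolve.
\end{theorem}

The proofs of these two theorems are topological, and they do not identify the asymptotic behaviour. We can identify it when the self-interaction of the cloud is repulsive.

\begin{theorem}\label{thm: cloud}
Let $k\ge3$, $0<\beta_{11}=\beta_{22}<\beta_{12}$ and $\beta_{33}<0$. Fix a symmetric matrix with these entries satisfying \eqref{ref}, with $|\beta_{13}-\beta_{23}|$ sufficiently large. For every symmetric matrix in a neighbourhood of it, \eqref{sysk} has a bounded radial solution, with $\Phi_j\equiv0$ for $j>3$, such that as $t\to+\infty$
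\[
\sum_{j=1}^2\|\Phi_j(t)-e^{i\theta_j(t)}P_j\|_{H^1}+\|\nabla\Phi_3(t)\|_2+\Big\|\Phi_3(t)-e^{i\theta_3(t)}\sqrt{\frac{M\kappa(t)}{2\pi}}\,\frac{e^{-\kappa(t)|x|}}{|x|}\Big\|_2\to0.
\]
Here $(P_1,P_2)$ is a positive standing wave profile for the first two equations, $M>0$, the $\theta_j$ are real, and $\kappa>0$ satisfies $\kappa(t)\to0$ and $t\kappa(t)^2\to+\infty$.
\end{theorem}

\begin{remark}
a) In Theorem \ref{thm: open} all the entries can be positive. Only a $3\times3$ principal block matters, and it can be multiplied by any positive number. Hence failure is typical when there are many components. If the $\beta_{jl}$, $j\le l$, are independent and uniform in $(0,1)$, the probability that all bounded solutions resolve is exponentially small in $k$.

b) The solution in Theorem \ref{thm: cloud} satisfies $e^{-it\Delta}\Phi(t)\wc0$ and $\|\Phi_3(t)\|_6\to0$, while $\|\Phi_3(t)\|_2^2=M$. Therefore \eqref{resolve} fails even with $L^2$ in place of $H^1$ and with arbitrary functions $S^l$. In particular, admitting breathers does not help. For cubic systems the $\dot H^1$ error in the decomposition of \cite{Tao1} cannot be an $H^1$ error, and the compact attractor of \cite{Tao2} has no analogue in dimension three.

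c) Several tools come from earlier work. The extraction of the radiation is from \cite{Tao1}. Shooting in an unstable direction is used in \cite{CMM}, the backward compactness argument goes back to \cite{Mer}, and the cone argument in Section \ref{sec: cloud} is that of \cite{MeZa}. Related phenomena are the flattening solitary waves of \cite{MaPi}, the effect of a second power at critical mass in \cite{LMR}, and the one-dimensional bound states generated by resonances in \cite{TuWe}.
\end{remark}

\section{Preliminaries}\label{sec: prelim}

We use the standard $H^1$ theory of \cite{Caz}, whose proofs apply to \eqref{sysk}: local existence, continuation as long as the $H^1$ norm is bounded, continuous dependence, persistence of $H^2$ regularity, and uniqueness in $L^\infty H^1$. Uniqueness and the Arzel\`a--Ascoli theorem give \emph{weak continuity of the flow}. Namely, let solutions $\Phi_n$ be uniformly bounded in $H^1$ on $[0,T_n]$, with $\Phi_n(0)\wc\Phi(0)$. If $t_n\in[0,T_n]$ and $t_n\to t<\infty$, then the solution $\Phi$ exists on $[0,t]$ and $\Phi_n(t_n)\wc\Phi(t)$.

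\begin{lemma}\label{lem: rad}
Let $\Phi$ be a bounded radial solution.
\begin{itemize}
\item[($i$)] $e^{-it\Delta}\Phi(t)$ has a weak $H^1$ limit $\Phi^+$ as $t\to+\infty$. Among solutions with a common $H^1$ bound, $\Phi(0)\mapsto\Phi^+$ is continuous from the strong to the weak topology.
\item[($ii$)] If $t_n\to+\infty$ and $\Phi(t_n)\wc S$, then
\[
\|S_j\|_2^2\le\|\Phi_j\|_2^2-\|\Phi_j^+\|_2^2,\qquad E(S)\le E(\Phi)-\tfrac12\|\nabla\Phi^+\|_2^2 .
\]
\item[($iii$)] If $\Phi$ resolves, then for some such sequence $S$ is the profile of a radial standing wave, possibly zero, and equality holds throughout ($ii$).
\end{itemize}
\end{lemma}

\begin{proof}
For a Schwartz function $\psi$ we have
\[
\Big|\frac d{dt}\langle\Phi(t),e^{it\Delta}\psi\rangle\Big|\le C\|\Phi(t)\|_3^3\,\|\psi\|_1\,t^{-3/2}.
\]
So the pairing converges, uniformly under a common bound. This proves ($i$).

Put $S_n=\Phi(t_n)-e^{it_n\Delta}\Phi^+$. By ($i$), $S_n$ is asymptotically orthogonal to $e^{it_n\Delta}\Phi^+$ in $L^2$ and in $\dot H^1$, component by component. Moreover $S_n\wc S$, and $\Phi(t_n)\to S$ in $L^4$ by radial compactness. This gives ($ii$), with equality if $S_n\to S$ in $H^1$.

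Assume \eqref{resolve}. If $|x_n^l|\to\infty$ along a subsequence, then $\Phi(t_n,\cdot+x_n^l)\wc S^l\ne0$, which contradicts compactness in $L^4$. Hence $J\le1$, and along a subsequence $\Phi(t_n)-e^{it_n\Delta}\Psi$ converges in $H^1$ to a profile $S$. Applying $e^{-it_n\Delta}$ we get $\Psi=\Phi^+$. Finally $S$ is radial, being the weak limit of $\Phi(t_n)$. So is its evolution, and thus it does not travel.
\end{proof}

By ($iii$), adding zero components preserves the failure of resolution. It is therefore enough to treat two cases.
\begin{itemize}
\item[(I)] $k=2$, with the coefficients of Theorem \ref{thm: two}, which are kept fixed.
\item[(II)] $k=3$, with a matrix close to one satisfying \eqref{ref}.
\end{itemize}
From now on all functions are radial. We write $\Phi=(u,v)$ with $v=\Phi_k$, and $b_j=\beta_{jk}$, $\mu=\beta_{kk}$. The indices $j,l$ run from $1$ to $k-1$.

A \emph{core} with masses $m=(m_j)$ is a positive solution of
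\begin{equation}\label{core}
-\Delta P_j+\omega_jP_j=\sum_l\beta_{jl}P_l^2P_j,\qquad\|P_j\|_2^2=m_j.
\end{equation}
The \emph{reference core} is $P_j=Q/\sqrt\Sigma$, $\omega_j=1$, where $\Sigma=\mu_1$ in case (I) and $\Sigma=\beta_{11}+\beta_{12}$ in case (II). Let
\[
(L_-f)_j=\Big(-\Delta+\omega_j-\sum_l\beta_{jl}P_l^2\Big)f_j,\qquad(L_+f)_j=(L_-f)_j-2P_j\sum_l\beta_{jl}P_lf_l .
\]
Let $\Pi$ be the $L^2$ projection onto the real vector functions $f$ with $f_j\perp P_j$ for all $j$, and let $A_\pm=\Pi L_\pm$, acting on the range of $\Pi$.

\begin{lemma}\label{lem: core}
For $m$ in a small closed cube $\cM$ centred at the reference masses, there is a core $P=P_m$ which depends smoothly, in $H^2$, on $m$ and on the coefficients. It satisfies $0<P_j\le Ce^{-c|x|}$, and its energy $e(m):=E(P_m,0)$ satisfies
\begin{equation}\label{emon}
e(m')\ge e(m)+c|m-m'|\qquad\text{if $m'\le m$ componentwise}.
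\end{equation}
The operators $A_\pm$ are invertible. There are $\sigma>0$ and $\xi,\xi^*\in H^2$ in the range of $\Pi$, continuous in the parameters, such that
\[
A_+\xi=-\sigma^2\xi^*,\qquad A_-\xi^*=\xi,\qquad\langle\xi,\xi^*\rangle=1,
\]
and, for $p,g\in H^1$ in the range of $\Pi$,
\begin{equation}\label{coer}
\langle A_+p,p\rangle+\langle A_-g,g\rangle\ge c\big(\|p\|_{H^1}^2+\|g\|_{H^1}^2\big)-C\langle p,\xi^*\rangle^2 .
\end{equation}
\end{lemma}

\begin{proof}
The operator $L_s=-\Delta+1-3Q^2$ has Morse index one and is invertible on radial functions \cite{Kwo,Wei}. We have $L_sQ=-2Q^3$ and $L_s(Q+x\cdot\nabla Q)=-2Q$. Since $Q+x\cdot\nabla Q$ is not orthogonal to $Q$, the compression $A_s$ of $L_s$ to $Q^\perp$ is invertible. It has Morse index one, because its form equals $-\frac34\int Q^4$ at $\frac32Q+x\cdot\nabla Q\in Q^\perp$.

At the reference point, $A_+=A_s$ in case (I). In case (II), $L_+$ acts as $L_s$ on the pairs $(f,f)$, and on the pairs $(f,-f)$ it acts as
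\[
L_a=-\Delta+1-Q^2+2\,\frac{\beta_{12}-\beta_{11}}{\Sigma}\,Q^2>0 .
\]
Thus $A_+=A_s\oplus A_a$, where $A_a>0$ is the compression of $L_a$. In both cases $A_+$ is invertible with index one, and $A_-$ is coercive.

The invertibility of $A_+$ is the hypothesis of the implicit function theorem for \eqref{core} in the unknowns $(P,\omega)$. The spectral properties just listed persist. In particular $P_j$ remains the lowest eigenfunction of the $j$-th component of $L_-$, so it is positive and decays exponentially. Inequality \eqref{emon} follows from $\pa e/\pa m_j=-\omega_j/2$.

The bounded operator $A_-^{-1/2}A_+^{-1}A_-^{-1/2}$ has exactly one negative eigenvalue $-\sigma^{-2}$, which is simple. If $\xi_0$ is a unit eigenvector, take $\xi^*=A_-^{-1/2}\xi_0$ and $\xi=-\sigma^2A_+^{-1}\xi^*$. The space $\{p\perp\xi^*\}$ is the $A_+$-orthogonal complement of the negative direction $\xi$. So $A_+$ is coercive there, and \eqref{coer} follows.
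\end{proof}

The constants $c,C>0$ will always be uniform for $m\in\cM$ and for coefficients near the reference ones. Shrinking these neighbourhoods does not affect them. We measure the distance from resonance by $\alpha=\alpha(m)$, where
\[
1+\alpha:=\max_{v\in\dot H^1\setminus\{0\}}\frac{\int_{\R^3}\sum_jb_jP_j^2v^2}{\int_{\R^3}|\nabla v|^2},\qquad V:=\frac1{1+\alpha}\sum_jb_jP_j^2 .
\]
At the reference point $V=\tau_0Q^2$ and $\alpha=0$. In case (I) we have $\alpha\equiv0$, because \eqref{tau} is unchanged when $Q$ is replaced by $tQ(t\,\cdot)$. A positive maximizer $\varphi$ solves $-\Delta\varphi=V\varphi$. With $r=|x|$, we put
\begin{gather*}
\rho(r):=4\pi r^2\varphi(r)^2,\qquad G=G(v):=\Pi\big(b_jP_j|v|^2\big)_j,\\
\cN(v):=\mu\int_{\R^3}|v|^4+2\langle A_+^{-1}G,G\rangle,\qquad\gamma=\gamma(m):=\cN(\varphi).
\end{gather*}
The second term in $\cN$ is the self-interaction of $v$ caused by the deformation of the core.

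\begin{lemma}\label{lem: res}
One can normalize $\varphi$ so that $\rho(\infty)=1$. Then:
\begin{itemize}
\item[($i$)] $\alpha$ and $\gamma$ are smooth in the parameters, $\rho\asymp\min\{r,1\}^2$, and $|\rho'|\le C\min\{r,1\}e^{-cr}$. Given $\eta>0$, we have $r\rho'\ge-\eta\rho$ close enough to the reference point.
\item[($ii$)] Under the assumptions of any of the three theorems, $\gamma>0$ near the reference point.
\item[($iii$)] In case (II), however small $\cM$ is, it has interior points $m^\pm$ with $\pm\alpha(m^\pm)>0$ for all matrices close enough to the reference one.
\end{itemize}
\end{lemma}

\begin{proof}
($i$) The number $1+\alpha$ is the top eigenvalue of a compact operator on $\dot H^1$. It is simple, since maximizers do not change sign. So it is smooth in the parameters, together with its eigenfunction. The function $y=\sqrt{4\pi}\,r\varphi$ solves $y''=-Vy$. As $\varphi\in L^6$, it is a multiple of the solution of
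\[
y(r)=1-\int_r^\infty(t-r)V(t)y(t)\,dt .
\]
We take the multiple to be $1$, which amounts to $\int V\varphi=\sqrt{4\pi}$. Then $y$ is continuous in the parameters in the $C^1[0,\infty)$ norm. Also $y(0)=0<y'(0)$, $y>0$ on $(0,\infty)$, and $|y'|\le Ce^{-cr}$. At the reference point $y'>0$, because $V>0$. The claims on $\rho=y^2$ follow. The identity $\varphi=(-\Delta)^{-1}(V\varphi)$ shows that $\varphi$ is smooth in the parameters with values in $L^4$, so $\gamma$ is smooth.

($ii$) We work at the reference point. Let $\psi$ be the projection of $Q\varphi^2$ on $Q^\perp$, which is not zero, and let $F=L_s^{-1}(Q\varphi^2)$. The function $t\mapsto\int t^2Q(tx)^2\varphi^2$ is maximal at $t=1$. Hence $Q\varphi^2\perp Q+x\cdot\nabla Q$, that is, $F\perp Q$. So $F=A_s^{-1}\psi$. Since $L_s$ has index one and $\langle L_sQ,Q\rangle<0$,
\[
\langle A_s^{-1}\psi,\psi\rangle=\langle L_sF,F\rangle\ge\frac{\langle L_sF,Q\rangle^2}{\langle L_sQ,Q\rangle}=-\frac{(\int Q^2\varphi^2)^2}{2\int Q^4}>-\frac12\int_{\R^3}\varphi^4 .
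\]
In case (I) this gives $\gamma>(\mu_2-\tau_0^2\mu_1)\int\varphi^4$. In case (II) it gives
\[
\gamma>\Big(\beta_{33}-\frac{\tau_0^2\Sigma}2\Big)\int_{\R^3}\varphi^4+\frac{(b_1-b_2)^2}{\Sigma}\langle A_a^{-1}\psi,\psi\rangle .
\]
The last pairing is positive and does not depend on $b_1-b_2$.

($iii$) At the reference point let $F=L_a^{-1}Q$, a positive function. The pair $(F,-F)$ solves the linearization of \eqref{core}, so it is tangent to the family $P_m$. The derivative of $\alpha$ in this direction is $2(b_1-b_2)\int P_1F\varphi^2/\int|\nabla\varphi|^2\ne0$.
\end{proof}

\section{Estimates near the resonance}\label{sec: est}

We begin with the cloud alone. For $v\in H^1$ we write $v=\varphi h$ and
\begin{gather*}
M:=\|v\|_2^2=\int_0^\infty\rho|h|^2dr,\qquad D^2:=\int_{\R^3}\big(|\nabla v|^2-V|v|^2\big)=\int_0^\infty\rho|h'|^2dr,\\
\cE(v):=\tfrac12D^2-\tfrac14\cN(v).
\end{gather*}
Note that $D\le C\|\nabla v\|_2$, and that $D>0$ if $v\ne0$ because $\varphi\notin L^2$. We fix $M_1>\sup1/\gamma$, and always assume that $M\le M_1$ and that $D$ is small. Integrating $(|h|^2)'$ on $(r,\infty)$ for $r\ge1$, and $h'$ on $(r,1)$ for $r<1$, we obtain
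\begin{equation}\label{hbound}
|h(r)|\le C\big(M^{1/4}D^{1/2}+Dr^{-1/2}\mathbf 1_{\{r<1\}}\big).
\end{equation}
Consequently
\begin{equation}\label{rough}
\|\nabla v\|_2^2+\|G\|_2\le CD,\qquad|\cN(v)|\le C\|v\|_4^4\le C(M+D^2)D^2 .
\end{equation}
So we can fix $0<M_0<\inf1/(4\gamma)$ such that
\begin{equation}\label{light}
|\cN(v)|\le D^2/2\quad\text{and}\quad\cE(v)\ge D^2/4\qquad\text{if }M\le M_0 .
\end{equation}

For heavier clouds we compare $h$ with an exponential. Given $\kappa\in(0,1]$, put
\[
z:=h'+\kappa h,\qquad R^2:=\int_0^\infty\rho|z|^2dr,\qquad q:=e^\kappa h(1).
\]
Then $h=qe^{-\kappa r}+\zeta$, where $\zeta(r)=\int_1^re^{-\kappa(r-t)}z(t)\,dt$. The inequalities of Cauchy--Schwarz and Young give
\begin{equation}\label{zeta}
|\zeta(r)|\le CR\big(\min\{r,1/\kappa\}^{1/2}+r^{-1/2}\big),\qquad\int_0^\infty\rho|\zeta|^2dr\le CR^2/\kappa^2 .
\end{equation}
Unless stated otherwise, we use this notation for $M\ge M_0$ and with
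\[
\kappa:=D/\sqrt M .
\]
In that case $\kappa\asymp D$, $R\le2D$ and $|q|^2\le CD$. The logarithm that drives all three proofs comes from
\[
\ell(\kappa):=\int_{\R^3}\varphi^4\big(1-e^{-4\kappa|x|}\big)\asymp\kappa|\log\kappa|\qquad(\kappa\to0).
\]

\begin{lemma}\label{lem: cloud}
If $M\ge M_0$ and $D$ is small, then
\begin{align}
|q|^2&=2M\kappa-R^2/\kappa+O(D^2+D^{1/2}R),\label{q}\\
\cE(v)&\ge\tfrac12(1-2\gamma M)D^2+\mu M\ell(\kappa)D^2+cR^2-CD^3 .\label{sharp}
\end{align}
If $R=0$, the two sides of \eqref{sharp} differ by $O(D^3)$.
\end{lemma}

\begin{proof}
Integration by parts gives $R^2=2D^2-\kappa\int\rho'|h|^2dr$. Since $\int\rho'dr=1$, \eqref{zeta} shows that $\int\rho'|h|^2dr=|q|^2+O(D^2+D^{1/2}R)$. This is \eqref{q}. In the same way, for any fixed $c>0$,
\begin{equation}\label{local}
\big\|e^{-c|x|}\big(|v|^2-|q|^2\varphi^2\big)\big\|_2\le C(D^2+D^{1/2}R).
\end{equation}
Furthermore,
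\[
\Big|\int_{\R^3}|v|^4-|q|^4\int_{\R^3}\varphi^4e^{-4\kappa|x|}\Big|\le C\int_0^\infty\frac{\rho^2}{r^2}\big(|q|^3|\zeta|+|\zeta|^4\big)dr\le C\Big(D^{3/2}R+\frac{R^4}\kappa\Big).
\]
These two estimates give
\[
\cN(v)=(\gamma-\mu\ell(\kappa))|q|^4+O(D^3+D^{3/2}R).
\]
We bound one factor $|q|^2$ by \eqref{q} without its negative term, and apply \eqref{q} to the other factor. This yields
\[
|q|^4\le4MD^2-2MR^2+C(D^3+D^{3/2}R),
\]
with equality up to $O(D^3)$ if $R=0$. As $\gamma-\mu\ell(\kappa)\ge c$, the term $D^{3/2}R$ is absorbed by Young's inequality.
\end{proof}

We now couple the cloud to the core. Let $\cU_\delta$ be the set of states $(u,v)$ such that
\[
m:=(\|u_j\|_2^2)_j\in\cM,\qquad M\le M_1,\qquad\inf_\theta\|u-(e^{i\theta_j}P_j)_j\|_{H^1}+\|\nabla v\|_2\le\delta .
\]
All the objects of Section \ref{sec: prelim} are evaluated at the masses $m$ of the state, so they are constant along the flow. For small $\delta$ we take $\theta_j=\arg\int u_jP_j$ and write
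\[
u_j=e^{i\theta_j}(P_j+w_j),\qquad w=f+ig .
\]
Then $g=\Pi g$ and $2\langle f_j,P_j\rangle=-\|w_j\|_2^2$. We define
\begin{gather*}
p:=\Pi f-A_+^{-1}G,\qquad\Omega:=\|p\|_{H^1}+\|g\|_{H^1},\qquad H:=E(u,v)-e(m),\\
X:=\langle p,\xi^*\rangle,\qquad Y:=\langle g,\xi\rangle,\qquad Z_\pm:=\sigma X\pm Y .
\end{gather*}
These quantities are continuous on $\cU_\delta$, and $\|w\|_{H^1}\le C(\Omega+D)$.

\begin{lemma}\label{lem: coord}
Let $\delta$ be small. In $\cU_\delta$ we have
\begin{align}
H&=\tfrac12\langle A_+p,p\rangle+\tfrac12\langle A_-g,g\rangle+\cE(v)+O(|\alpha|D+\Omega^3+D^3),\label{H=}\\
H&\ge c\,\Omega^2-CX^2+\cE(v)-C|\alpha|D-CD^3 .\label{H>}
\end{align}
Along a solution in $\cU_\delta$,
\begin{gather}
\|\pa_t\Pi f-A_-g\|_2+\|\pa_tg+A_+p\|_2\le C(\Omega^2+D^2),\label{lin}\\
|\dot X-Y|+|\dot Y-\sigma^2X|+|\dot Z_\pm\mp\sigma Z_\pm|\le C(\Omega^2+D^{3/2}).\label{ode}
\end{gather}
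\end{lemma}

\begin{proof}
The functions $u$ and $P$ have the same masses, and $P$ is a critical point of $E(\cdot,0)+\frac12\sum\omega_j\|u_j\|_2^2$. Using $f-\Pi f=O(\|w\|_2^2)$ and \eqref{rough}, we get
\[
H=\tfrac12\langle A_+\Pi f,\Pi f\rangle+\tfrac12\langle A_-g,g\rangle-\langle G,\Pi f\rangle+\frac{D^2}2-\frac\mu4\int_{\R^3}|v|^4+O\big(|\alpha|D+(\Omega+D)^3\big).
\]
Completing the square gives \eqref{H=}, and \eqref{coer} then gives \eqref{H>}.

With $\nu_j=\dot\theta_j-\omega_j$, the equation for $u$ reads
\[
i\pa_tw_j=(L_+f+iL_-g)_j+\nu_j(P_j+w_j)-b_jP_j|v|^2+O_{L^2}\big(\|w\|_{H^1}^2+D\|w\|_{H^1}\big).
\]
Pairing the real part with $P_j$ gives $|\nu_j|\le C(\Omega+D)$. Applying $\Pi$ gives \eqref{lin}.

The current of $v$ is $\im(\bar v\,\pa_rv)=\varphi\im(\bar vh')$, and for $M\ge M_0$ it also equals $\varphi\im(\bar vz)$. So, for a real $\psi\in H^2$,
\begin{equation}\label{current}
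\Big|\frac d{dt}\int_{\R^3}\psi|v|^2\Big|\le2\|\nabla\psi\|_3\|v\|_6D\le C\|\psi\|_{H^2}D^{1/2}D,
\end{equation}
and the last factor $D$ can be replaced by $R$ if $M\ge M_0$. In particular $\frac d{dt}\langle G,A_+^{-1}\xi^*\rangle=O(D^{3/2})$. Now \eqref{ode} follows by pairing \eqref{lin} with $\xi^*$ and $\xi$.
\end{proof}

The equation for the cloud is
\begin{equation}\label{heq}
i\rho\,\pa_th+(\rho h')'+\rho Wh=0,\qquad W=\mu|v|^2+W_0,
\end{equation}
where $W_0=\alpha V+\sum_jb_j(2P_jf_j+|w_j|^2)$. From the definitions,
\begin{gather}
\|W_0\|_2+\int_0^\infty r|W_0|\,dr\le C(|\alpha|+\Omega+D),\label{W0}\\
\int_{\R^3}W|v|^2=\cN(v)+2\langle G,p\rangle+O(|\alpha|D+\Omega^2D+D^3).\label{Wv}
\end{gather}
We need a virial identity adapted to the weight $\rho$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $L\ge1$ put $\chi_L=\chi(\cdot/L)$ and
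\[
a_L:=\frac1\rho\int_0^r\rho\chi_L,\qquad I_L:=\im\int_0^\infty\rho a_L\bar hh'\,dr,\qquad\Lambda_L:=\kappa\int_0^\infty\frac{\rho^2a_L}{r^2}|h|^4dr .
\]
We have $0\le a_L\le C\min\{r,L\}$, and $a_L\ge cr$ on $[1,L]$. Hence $|I_L|\le CLR$ and $\Lambda_L\ge0$.

\begin{lemma}\label{lem: virial}
For every $\eta>0$ there are $\delta,C_\eta>0$ such that, along any solution in $\cU_\delta$ with $M\ge M_0$,
\[
\Big|\dot I_L-4\cE(v)+2\langle G,p\rangle-\frac\mu{2\pi}\Lambda_L+2\int_0^\infty\big(a_L\rho'|z|^2+\rho(1-\chi_L)|h'|^2\big)dr\Big|\le\Theta
\]
and $\Lambda_L\ge cD^3|\log D|-\Theta$. Here $c$ does not depend on $\eta$, and
\[
\Theta:=\eta(R^2+\Omega^2)+C_\eta\Big(D^3+|\alpha|D+\frac DLe^{-cDL}\Big).
\]
\end{lemma}

\begin{proof}
Since $(\rho a_L)'=\rho\chi_L$, the operator $a_L\pa_r+\chi_L/2$ is antisymmetric in $L^2(\rho\,dr)$. Testing \eqref{heq} with $a_Lh'+\chi_Lh/2$ we find
\begin{multline*}
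\dot I_L=2\int(\rho\chi_L-a_L\rho')|h'|^2dr-\int\rho\chi_LW|h|^2dr\\
-2\int\rho a_LW\re(\bar hh')\,dr+\int\rho\chi_L'\re(\bar hh')\,dr .
\end{multline*}
This holds for $H^2$ solutions, and then for $H^1$ solutions by approximation. We examine the four terms, using \eqref{hbound} and $h'=z-\kappa h$.

In the first term, $|a_L\rho'|\le C\rho e^{-cr}$ implies
\[
\int a_L\rho'|h'|^2dr=\int a_L\rho'|z|^2dr+O(D^3+D^{3/2}R).
\]
In the second term, removing $\chi_L$ costs at most $CDL^{-1}(|\alpha|+\Omega+D)$, by \eqref{W0}. We then use \eqref{Wv} and $2D^2-\cN(v)=4\cE(v)$.

In the third term, \eqref{W0} bounds the contribution of $W_0$ by
\[
C(D^2+D^{1/2}R)(|\alpha|+\Omega+D).
\]
The contribution of $\mu|v|^2$ is $\frac\mu{2\pi}\Lambda_L+O(D^{3/2}R)$, because $\int\rho^3r^{-2}|h|^6dr\le CD^3$.

The fourth term is always $O(D/L)$. By \eqref{zeta}, the $L^2(L,\infty)$ norms of $\kappa h$ and $h'$ are at most $C(\kappa e^{-\kappa L}+R)$. So this term is also bounded by
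\[
\frac{CR^2}{DL}+\frac{CD}Le^{-cDL}.
\]
We use the latter bound when $DL$ exceeds a large constant depending on $\eta$, and the former otherwise. After Young's inequality, all the errors above are bounded by $\Theta$ for small $\delta$.

It remains to estimate $\Lambda_L$. If $DL<1$ or $R>D^{5/4}$, then $D^3|\log D|\le\Theta$ and there is nothing to prove. Otherwise \eqref{q} and \eqref{zeta} give $|h|^2\ge cD$ on $[1,1/D]$. Hence $\Lambda_L\ge cD^3\int_1^{1/D}dr/r$.
\end{proof}

The core is unstable, and the next statement shows that $Z_+$ is the only coordinate that has to be controlled on this account.

\begin{lemma}\label{lem: tube}
There is $K>0$ such that the following holds for all small $\eps$. Consider a datum in $\cU_\delta$ with
\begin{equation}\label{data}
H<\eps^3,\qquad|\alpha|<\eps^2,\qquad D<\eps,\qquad\Omega<\eps,\qquad|Z_\pm|<3K\eps^{3/2}.
\end{equation}
The solution exists up to the first time $T\in(0,+\infty]$ at which $|Z_+|=3K\eps^{3/2}$ or $D=\eps$. Up to that time,
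\begin{equation}\label{tube}
\|w\|_{H^1}+\|\nabla v\|_2^2\le C\eps,\qquad|X|+|Y|\le C\eps^{3/2},
\end{equation}
and $\frac d{dt}|Z_+|>0$ whenever $|Z_+|\ge K\eps^{3/2}$. If in addition $\mu>0$ and $2\gamma M<1+2\eps$, then $D$ does not reach $\eps$.
\end{lemma}

\begin{proof}
As long as $D\le\eps$ and $\Omega\le\eps^{3/4}$, the right-hand side of \eqref{ode} is at most $C_1\eps^{3/2}$. Take $K=2C_1/\inf\sigma$. Above the level $K\eps^{3/2}$, the derivative of $|Z_+|$ is then positive and that of $|Z_-|$ is negative. So $|Z_-|<3K\eps^{3/2}$. Before time $T$, \eqref{H>} and \eqref{rough} give $\Omega\le C\eps$. This closes the continuity argument and proves \eqref{tube}.

Inequality \eqref{H>} also gives $\cE(v)\le C\eps^3$. Under the additional assumptions, \eqref{light} or \eqref{sharp} shows that $\cE(v)\ge c\eps^3|\log\eps|$ when $D=\eps$. These bounds are incompatible for small $\eps$.
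\end{proof}

We shall apply the lemma with $m$ in a fixed compact subset of the interior of $\cM$. A weak limit of states that satisfy \eqref{tube} and have core masses $m$ then lies in $\cU_{C\sqrt\eps}$, and its core masses are $m+O(\eps)$.

Our initial data are the real states $\Phi[m,M,\kappa,X]$ defined by
\begin{gather*}
v=q\varphi e^{-\kappa|x|},\qquad q\ge0,\qquad\|v\|_2^2=M,\\
F=A_+^{-1}G(v)+X\xi,\qquad u_j=\big(1-\|F_j\|_2^2/m_j\big)^{1/2}P_j+F_j,
\end{gather*}
with $\kappa$ and $X$ small. They have core masses $m$, and $D=\kappa\sqrt M$, $R=0$, $g=0$, $p=X\xi$, $Z_\pm=\sigma X$. Since $\langle A_+p,p\rangle=-\sigma^2X^2$, \eqref{H=} gives
\begin{equation}\label{Hdata}
H\le\cE(v)+C(|\alpha|D+D^3).
\end{equation}

\section{Proof of Theorem \ref{thm: two}}\label{sec: two}

In this section $\mu>0$. The lemmas hold in both cases (I) and (II), and will be used again for Theorem \ref{thm: open}. The first one concerns all the standing waves near the core, whether or not they are minimizers.

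\begin{lemma}\label{lem: waves}
Let $\delta$ be small, and let $(u,v)\in\cU_\delta$ be the profile of a standing wave with $v\ne0$. Then
\[
H\le C|\alpha|D-cD^3|\log D| .
\]
\end{lemma}

\begin{proof}
Along a standing wave $w$ is constant, so \eqref{lin} gives $\Omega\le CD^2$. Therefore $H=\cE(v)+O(|\alpha|D+D^3)$. If $\lambda$ is the frequency of $v$, then
\begin{equation}\label{stat}
-(\rho h')'+\lambda\rho h=\rho Wh .
\end{equation}
We claim that $\lambda>0$. The function $y=rv\in L^2(1,\infty)$ solves $y''=(\lambda-V-W)y$, and $\int_1^\infty r^2|V+W|\,dr<\infty$ because the masses are finite. If $\lambda\le0$, every nonzero solution behaves at infinity like a nonzero solution of $y''=\lambda y$, and is not square integrable. This proves the claim.

Testing \eqref{stat} with $h$ and using \eqref{Wv}, we get
\begin{equation}\label{nehari}
D^2+\lambda M=\cN(v)+O(|\alpha|D+D^3).
\end{equation}
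If $M\le M_0$, this and \eqref{light} imply $D\le C|\alpha|$. Whenever $D\le C|\alpha|$, the lemma follows from $\cE(v)\le CD^2$. So we may assume that $M\ge M_0$ and $|\alpha|\le D$.

Now \eqref{nehari} gives $\tilde\kappa:=\sqrt\lambda\le CD$. Define $\tilde\zeta$ and $\tilde R$ with $\tilde\kappa$ in place of $\kappa$. Testing \eqref{stat} with $\tilde\zeta$ and integrating by parts,
\[
\tilde R^2=\re\int_0^\infty(\rho W-\tilde\kappa\rho')\,\bar h\tilde\zeta\,dr\le CD^{3/2}\tilde R,
\]
where we used \eqref{hbound}, \eqref{zeta} and \eqref{W0}. The triangle inequality gives $|\kappa-\tilde\kappa|\sqrt M\le\tilde R$, whence $R\le2\tilde R\le CD^{3/2}$.

Finally, $I_L$ is constant in time. We apply Lemma \ref{lem: virial} with $\eta=1$ and let $L\to\infty$. Since $\mu>0$ and $R^2+|\langle G,p\rangle|\le CD^3$, we obtain
\[
4\cE(v)\le C(D^3+|\alpha|D)-cD^3|\log D| .\qedhere
\]
\end{proof}

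By \eqref{H>} and \eqref{light}, we can fix $K_0$ so that the conserved quantity
\[
\cF=\cF(m,E):=E-e(m)+K_0\alpha(m)^2
\]
satisfies
\begin{equation}\label{F>}
\cF\ge c(\Omega^2+D^2)-CX^2\qquad\text{in $\cU_\delta$, if }M\le M_0 .
\end{equation}
If $m'\le m$, $E'\le E$, and $|\alpha|$ is small at both $m$ and $m'$, then \eqref{emon} gives
\begin{equation}\label{Fmon}
\cF(m',E')\le\cF(m,E)-c|m-m'| .
\end{equation}

We next build a family of data indexed by $s\in[-1,1]\times[0,1]^2$. In case (I), let $m(s_3)$ be the reference mass for all $s_3$. In case (II), let $m(s_3)$ run through a piece of the segment $[m^-,m^+]$ on which $|\alpha|\le\eps^{7/2}$, with $\alpha(m(0))=-\eps^{7/2}$ and $\alpha(m(1))=\eps^{7/2}$. Consider
\[
\Phi\Big[m(s_3),\ \frac{(1+\eps)s_2}{2\gamma},\ \eps^2,\ \frac{2K\eps^{3/2}s_1}\sigma\Big].
\]
Here $D\le C\eps^2$. When $s_2=1$, \eqref{Hdata} and Lemma \ref{lem: cloud} give $\cF\le-c\eps^5+C\eps^{11/2}$. Thus, for small $\eps$:
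\begin{itemize}
\item[(F1)] \eqref{data} holds, $2\gamma M<1+2\eps$, and $\cF<C\eps^4$;
\item[(F2)] $\pm Z_+>K\eps^{3/2}$ if $s_1=\pm1$;
\item[(F3)] $M<M_0$ if $s_2=0$, and $\cF<0$ if $s_2=1$;
\item[(F4)] in case (II), $\alpha<-\eps^{7/2}/2$ if $s_3=0$, and $\alpha>\eps^{7/2}/2$ if $s_3=1$.
\end{itemize}
These inequalities are strict and the family is compact. After a cut-off and a mollification, we may therefore assume that the data are real, radial and in $C_c^\infty$.

Let $T(s)$ be the time in Lemma \ref{lem: tube}, and let $\cG=\{s:T(s)=+\infty\}$. Define
\[
\Gamma_1(s):=e^{-T(s)}Z_+(T(s))\quad\text{outside }\cG,\qquad\Gamma_1:=0\quad\text{on }\cG .
\]
An exit can only take place through $|Z_+|=3K\eps^{3/2}$, and it is transversal. By continuous dependence $\Gamma_1$ is continuous, so $\cG$ is compact. By (F2), $\pm\Gamma_1\ge0$ on $\{s_1=\pm1\}$.

For $s\in\cG$ the solutions are uniformly bounded. Let $m^\infty$, $M^\infty$ and $E^\infty$ be the masses and the energy that are not radiated, namely the right-hand sides in Lemma \ref{lem: rad}($ii$). Put $\cF^\infty=\cF(m^\infty,E^\infty)$. Since $m^\infty=m+O(\eps)$, we have $\alpha(m^\infty)=O(\eps)$, and \eqref{Fmon} applies. The sets
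\[
\cA:=\{s\in\cG:M^\infty<M_0\},\qquad\cB:=\{s\in\cG:\cF^\infty<0\}
\]
correspond to escape and to binding of the cloud.

\begin{lemma}\label{lem: sets}
The sets $\cA$ and $\cB$ are disjoint and relatively open in $\cG$. They contain $\cG\cap\{s_2=0\}$ and $\cG\cap\{s_2=1\}$, respectively.
\end{lemma}

\begin{proof}
By Lemma \ref{lem: rad}($i$), the functions $m_j^\infty$, $M^\infty$ and $E^\infty$ are upper semicontinuous on $\cG$. If $s^n\to s$ and $m^\infty(s^n)\to m'$, then \eqref{Fmon} gives
\begin{equation}\label{usc}
\limsup_{n\to\infty}\cF^\infty(s^n)\le\cF^\infty(s)-c|m^\infty(s)-m'| .
\end{equation}
So both sets are open. The inclusions follow from (F3), as $M^\infty\le M$ and $\cF^\infty\le\cF$.

Suppose that $s\in\cA\cap\cB$, and let $S$ be a weak limit of $\Phi(t_n)$ with $t_n\to+\infty$. By weak continuity of the flow, the solution with datum $S$ stays in $\cU_{C\sqrt\eps}$ for all $t\ge0$. By Lemma \ref{lem: rad}($ii$) and \eqref{Fmon}, it has $M<M_0$ and $\cF<0$. For this solution \eqref{F>} gives $|Y|+\Omega+D\le C|X|$ and $X^2\ge c|\cF|$. Then \eqref{ode} implies
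\[
\frac d{dt}(XY)\ge\sigma^2X^2-C|X|^{5/2}\ge c|\cF|>0 .
\]
This is impossible, because $XY$ is bounded.
\end{proof}

Let $\cZ:=\cG\setminus(\cA\cup\cB)$, a compact set, and let
\[
\Gamma_2(s):=\dist\big(s,(\cG\setminus\cB)\cup\{s_2=0\}\big)-\dist\big(s,(\cG\setminus\cA)\cup\{s_2=1\}\big).
\]
Then $\Gamma_2\le0$ on $\{s_2=0\}$ and $\Gamma_2\ge0$ on $\{s_2=1\}$. By Lemma \ref{lem: sets}, $\Gamma_2<0$ on $\cA$ and $\Gamma_2>0$ on $\cB$. Hence
\begin{equation}\label{zeros}
\{\Gamma_1=\Gamma_2=0\}\subset\cZ .
\end{equation}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm: two}]
By the Poincar\'e--Miranda theorem on the square $\{s_3=0\}$ and \eqref{zeros}, there is $s\in\cZ$. Suppose that the corresponding solution resolves. Lemma \ref{lem: rad}($iii$) then provides a standing wave in $\cU_{C\sqrt\eps}$ with $M\ge M_0$ and $\cF\ge0$. In case (I) we have $\alpha\equiv0$, so $H=\cF\ge0$. This contradicts Lemma \ref{lem: waves}.
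\end{proof}

\section{Systems with many components}

We turn to Theorem \ref{thm: open}, so we are in case (II) with $\mu>0$. Now the core is resonant only if its \emph{final} masses satisfy $\alpha(m^\infty)=0$. We cannot prescribe $m^\infty$, and we do not know that it is continuous in the data. What saves the argument is that, under resolution, its jumps on $\cZ$ are too small to change the sign of $\alpha$.

\begin{lemma}\label{lem: sign}
Let $\eps$ be small, and suppose that the solution resolves for every $s\in\cZ$. Then $\cZ$ is the union of the sets
\[
\cZ^\pm:=\{s\in\cZ:\pm\alpha(m^\infty(s))>0\},
\]
and both are compact. Moreover, $\cZ^+$ does not meet $\{s_3=0\}$, and $\cZ^-$ does not meet $\{s_3=1\}$.
\end{lemma}

\begin{proof}
Let $s\in\cZ$ and $\alpha^\infty=\alpha(m^\infty(s))$. We apply Lemma \ref{lem: waves} to the standing wave given by Lemma \ref{lem: rad}($iii$), for which $0<D\le C\sqrt\eps$. This gives
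\begin{equation}\label{small}
0\le\cF^\infty(s)<C|\alpha^\infty|D+K_0|\alpha^\infty|^2\le C\sqrt\eps\,|\alpha^\infty| .
\end{equation}
In particular $\alpha^\infty\ne0$, so $\cZ=\cZ^+\cup\cZ^-$.

Let $s^n\in\cZ^+$ converge to $s$. Along a subsequence $m^\infty(s^n)\to m'$, with $\alpha(m')\ge0$. Since $\cF^\infty(s^n)\ge0$, \eqref{usc} and \eqref{small} imply
\[
|\alpha(m')-\alpha^\infty|\le C|m^\infty(s)-m'|\le C\sqrt\eps\,|\alpha^\infty|\le\tfrac12|\alpha^\infty| .
\]
Thus $\alpha^\infty>0$, and $\cZ^+$ is closed. The same argument applies to $\cZ^-$.

For $s\in\cZ$, \eqref{Fmon} and (F1) give $0\le\cF^\infty\le C\eps^4-c|m-m^\infty|$. So $\alpha^\infty=\alpha(m)+O(\eps^4)$, and the last claim follows from (F4).
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm: open}]
Take any matrix so close to the reference one that Lemmas \ref{lem: core} and \ref{lem: res} apply. Suppose that the solution resolves for every $s\in\cZ$, and put
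\[
\Gamma_3(s):=\dist\big(s,\cZ^-\cup\{s_3=0\}\big)-\dist\big(s,\cZ^+\cup\{s_3=1\}\big).
\]
Then $\Gamma_3\le0$ on $\{s_3=0\}$ and $\Gamma_3\ge0$ on $\{s_3=1\}$. By the Poincar\'e--Miranda theorem, $\Gamma_1$, $\Gamma_2$ and $\Gamma_3$ have a common zero, which lies in $\cZ$ by \eqref{zeros}. But Lemma \ref{lem: sign} shows that $\Gamma_3$ does not vanish on $\cZ$, a contradiction.
\end{proof}

\section{A spreading solution}\label{sec: cloud}

It remains to prove Theorem \ref{thm: cloud}. We are in case (II) with $\mu<0<\gamma$. The logarithmic term has the opposite sign, and it now yields a monotone quantity.

By Lemma \ref{lem: res}($iii$), there is an interior point $\bar m$ of $\cM$ with $\alpha(\bar m)=0$. Let $M_c=1/(2\gamma(\bar m))$. We consider solutions such that
\begin{equation}\label{class}
m\le\bar m,\qquad M_0\le M\le M_c,\qquad E\le e(\bar m).
\end{equation}

\begin{lemma}\label{lem: mono}
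Let the neighbourhoods of the reference point be small enough. There are $K_1,\delta>0$ such that, along any solution in $\cU_\delta$ satisfying \eqref{class},
\begin{equation}\label{OR}
\Omega^2+R^2\le C\big(X^2+D^3|\log D|\big),
\end{equation}
and $J_L:=I_L-2\langle A_+^{-1}G,g\rangle-K_1XY$ satisfies
\begin{equation}\label{mono}
\dot J_L\le H-c\big(X^2+D^3|\log D|\big)+C\frac DLe^{-cDL}.
\end{equation}
If the solution stays in $\cU_\delta$ for all $t\ge0$, then $H=0$, $m=\bar m$, and $\liminf_{t\to+\infty}D=0$.
\end{lemma}

\begin{proof}
By \eqref{emon} and \eqref{class}, $H\le-c|m-\bar m|$. Hence $|\alpha|\le C|H|$ and $2\gamma M-1\le C|H|$. For small $\delta$, \eqref{H>} and \eqref{sharp} become
\[
\cE(v)+c\,\Omega^2\le\tfrac12H+C(X^2+D^3),\qquad\cE(v)\ge cR^2-C|H|D^2-CD^3|\log D| .
\]
Together they give \eqref{OR}.

From \eqref{lin}, from \eqref{current} with the factor $R$, and from \eqref{ode},
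\begin{gather*}
\frac d{dt}\langle A_+^{-1}G,g\rangle=-\langle G,p\rangle+O\big(D^{1/2}R\,\Omega+D\Omega^2+D^3\big),\\
\frac d{dt}(XY)\ge\frac{\sigma^2}2X^2-C(\Omega^4+D^3).
\end{gather*}
The first identity cancels the term $\langle G,p\rangle$ in Lemma \ref{lem: virial}. Close to the reference point, Lemma \ref{lem: res}($i$) gives $\int a_L\rho'|z|^2dr\ge-C\eta R^2$. Since $\mu<0$, we arrive at
\[
\dot J_L\le2H+CX^2-cD^3|\log D|-\frac{K_1\sigma^2}2X^2+CK_1(\Omega^4+D^3)+C\Theta,
\]
with $c,C$ independent of $\eta$ and $K_1$. In view of \eqref{OR}, we obtain \eqref{mono} by choosing first $\eta$ small, then $K_1$ large, and then $\delta$ small. The choice of $\eta$ involves only uniform constants. So the neighbourhoods can be shrunk accordingly before $\bar m$ is selected.

If the solution stays in $\cU_\delta$, then $J_L$ is bounded for each $L$. Averaging \eqref{mono} in time gives
\[
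|H|+c\limsup_{T\to\infty}\frac1T\int_0^TD^3\,dt\le\frac CL,
\]
and we let $L\to\infty$.
\end{proof}

\begin{lemma}\label{lem: exist}
For every small $\eps$ there is a solution that satisfies \eqref{class} and stays in $\cU_{C\sqrt\eps}$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $\kappa_n\to0$, and consider the data $\Phi[\bar m,M_c,\kappa_n,X]$ with $\sigma|X|\le2K\eps^{3/2}$. For large $n$ they have $H<0$, by \eqref{Hdata}, Lemma \ref{lem: cloud} and $\mu<0$. So they satisfy \eqref{data} and \eqref{class}. By Lemma \ref{lem: mono}, the time $T$ of Lemma \ref{lem: tube} is finite for each $X$.

If $D(T)<\eps$ for every $X$, the sign of $Z_+(T)$ would be locally constant in $X$. But it takes opposite values at the two ends of the interval. Hence there is a solution $\Phi_n$ of this family that satisfies \eqref{tube} on an interval $[0,T_n]$ and has $D(T_n)=\eps$.

We reverse time, setting $\tilde\Phi_n(t)=\overline{\Phi_n(T_n-t)}$. Along a subsequence $\tilde\Phi_n(0)$ converges weakly. Let $\Phi=(u,v)$ be the solution with the limit as its datum. By weak lower semicontinuity and radial compactness in $L^4$, it has $m\le\bar m$, $M\le M_c$ and $E\le e(\bar m)$.

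For the states $\tilde\Phi_n(0)$, the number $\kappa=\eps/\sqrt{M_c}$ does not depend on $n$. By \eqref{zeta}, \eqref{tube} and \eqref{OR},
\[
\|\tilde v_n(0)-q_n\varphi e^{-\kappa|x|}\|_2^2\le CR^2/\kappa^2\le C\eps|\log\eps|,
\]
with $q_n$ bounded. Hence $\sqrt M\ge\sqrt{M_c}-C(\eps|\log\eps|)^{1/2}$, and \eqref{class} holds.

Finally, $\tilde v_n(T_n)\wc0$ because $\kappa_n\to0$. If a subsequence of $T_n$ had a finite limit $T$, weak continuity of the flow would give $v(T)=0$, against conservation of mass. So $T_n\to+\infty$, and weak continuity shows that $\Phi(t)\in\cU_{C\sqrt\eps}$ for all $t\ge0$.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{thm: cloud}]
Take the solution of Lemma \ref{lem: exist}. By Lemma \ref{lem: mono} it has $H=0$, $m=\bar m$ and $\liminf D=0$. We first show that for large $t$
\begin{equation}\label{slave}
|X|+|Y|\le CD^{3/2}.
\end{equation}
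Let $N=\int Q^2|v|^2$. By \eqref{rough} and \eqref{current}, $0<N\le CD$ and $|\dot N|\le CD^{3/2}$. If $|X|\le D^{4/3}$, then \eqref{OR}, \eqref{q} and \eqref{local} give $N\ge cD$. So in all cases $D^{3/2}\le CN^{3/2}+|X|^{9/8}$. Put $U=N^{3/2}$ and $|Z|=|Z_+|+|Z_-|$. From \eqref{ode} and \eqref{OR},
\[
|\dot Z_\pm\mp\sigma Z_\pm|\le C_2U+o(1)|Z|,\qquad|\dot U|\le o(1)(U+|Z|),
\]
where $o(1)\to0$ as $\eps\to0$. Let $K_2=8C_2/\sigma$.

Where $|Z_+|-|Z_-|-K_2U$ is positive, its derivative is at least $\sigma|Z_+|/2$. As this quantity is bounded, it is never positive. It follows that, where $|Z_-|\ge K_2U$, both $|Z_-|$ and $|Z_-|-K_2U$ have derivative at most $-\sigma|Z_-|/2$. Therefore either $|Z_-|\le K_2U$ for all large $t$, or $Z_\pm$, $U$ and $D$ decay exponentially.

The formula for the current gives
\begin{equation}\label{flux}
\Big|\frac d{dt}\int_{\R^3}\chi_L|v|^2\Big|\le\frac{CR}L\le\frac{CD}L .
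\end{equation}
In the second alternative we would thus have $\int\chi_L|v(t)|^2\ge M/2$ for some $L$ and all $t$, although $\|v(t)\|_6\to0$. So the first alternative holds, and \eqref{slave} is proved. For large $t$ we now have
\begin{equation}\label{late}
N\asymp D,\qquad\Omega+R+L^{-1}|J_L|\le CD^{3/2}|\log D|^{1/2}.
\end{equation}

Next we prove that $D\to0$. Suppose instead that $\limsup D>d_0>0$. For every small $d$ there is an arbitrarily late interval $[t_1,t_2]$ on which $D\ge d$ and $\max D\ge d_0$, with $D(t_1)=D(t_2)=d$. Take $L=d^{-5/4}$. On this interval $DL\ge D^{-1/4}$, so the last term in \eqref{mono} is absorbed by the preceding one. Since $|\frac d{dt}N^{5/2}|\le CD^3$, we deduce from \eqref{mono} and \eqref{late} that
\[
cd_0^{5/2}-Cd^{5/2}\le\int_{t_1}^{t_2}D^3\,dt\le Cd^{1/4}|\log d|^{1/2}.
\]
This is false for small $d$.

Hence $D$, $\kappa$ and $\Omega$ tend to zero, and so do $\|w\|_{H^1}$ and $\|\nabla v\|_2$. Moreover $R/\kappa\to0$. By \eqref{zeta} and \eqref{q},
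\[
\|v-q\varphi e^{-\kappa|x|}\|_2\to0,\qquad\frac{|q|^2}{2M\kappa}\to1 .
\]
As $\varphi-(\sqrt{4\pi}\,|x|)^{-1}\in L^2$, this is the stated asymptotic form of $\Phi_3$.

Finally, let $t$ be large and put $d=2\kappa(t)$. Let $t_1<t$ be the last time at which $\kappa=d$; it tends to infinity with $t$. Take $L=1/d$. By the asymptotic form of $v$, the integral $\int\chi_L|v|^2$ changes by at least $c>0$ between $t_1$ and $t$. On that interval $\kappa\le d$, so \eqref{flux} and \eqref{late} give $c\le Ct\,d^{5/2}|\log d|^{1/2}$. Since $d\to0$, we conclude that $t\kappa(t)^2\to+\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADFT}
R.~Adami, G.~Dell'Antonio, R.~Figari and A.~Teta.
\newblock Blow-up solutions for the Schr\"odinger equation in dimension three with a concentrated nonlinearity.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 21, 121--137, 2004.

\bibitem{BJS}
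T.~Bartsch, L.~Jeanjean and N.~Soave.
\newblock Normalized solutions for a system of coupled cubic Schr\"odinger equations on $\R^3$.
\newblock {\em J. Math. Pures Appl.} 106, 583--614, 2016.

\bibitem{BZZ}
T.~Bartsch, X.~Zhong and W.~Zou.
\newblock Normalized solutions for a coupled Schr\"odinger system.
\newblock {\em Math. Ann.} 380, 1713--1740, 2021.

\bibitem{CFNT}
C.~Cacciapuoti, D.~Finco, D.~Noja and A.~Teta.
\newblock The point-like limit for a NLS equation with concentrated nonlinearity in dimension three.
\newblock arXiv:1511.06731.

\bibitem{CaPa}
L.~Campos and A.~Pastor.
\newblock Threshold solutions for cubic Schr\"odinger systems.
\newblock arXiv:2210.07369.

\bibitem{Caz}
T.~Cazenave.
\newblock {\em Semilinear Schr\"odinger equations}.
\newblock Courant Lecture Notes 10, American Mathematical Society, 2003.

\bibitem{CHS}
X.~Chen, J.~Holmer and S.~Shen.
\newblock A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation.
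\newblock arXiv:2611.17291.

\bibitem{CMM}
R.~C\^ote, Y.~Martel and F.~Merle.
\newblock Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations.
\newblock {\em Rev. Mat. Iberoam.} 27, 273--302, 2011.

\bibitem{FaPa}
L.~G. Farah and A.~Pastor.
\newblock Scattering for a 3D coupled nonlinear Schr\"odinger system.
\newblock arXiv:1603.05723.

\bibitem{Kwo}
M.~K. Kwong.
\newblock Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$.
\newblock {\em Arch. Rational Mech. Anal.} 105, 243--266, 1989.

\bibitem{LMR}
S.~Le Coz, Y.~Martel and P.~Rapha\"el.
\newblock Minimal mass blow up solutions for a double power nonlinear Schr\"odinger equation.
\newblock {\em Rev. Mat. Iberoam.} 32, 795--833, 2016.

\bibitem{LiSo}
B.~Liu and A.~Soffer.
\newblock The large time asymptotics of nonlinear multichannel Schr\"odinger equations.
\newblock arXiv:2501.07732.

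\bibitem{MaPi}
Y.~Martel and D.~Pilod.
\newblock Full family of flattening solitary waves for the critical generalized KdV equation.
\newblock {\em Comm. Math. Phys.} 378, 1011--1080, 2020.

\bibitem{Mer}
F.~Merle.
\newblock Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity.
\newblock {\em Comm. Math. Phys.} 129, 223--240, 1990.

\bibitem{MeZa}
F.~Merle and H.~Zaag.
\newblock Optimal estimates for blowup rate and behavior for nonlinear heat equations.
\newblock {\em Comm. Pure Appl. Math.} 51, 139--196, 1998.

\bibitem{Sof}
A.~Soffer.
\newblock Soliton dynamics and scattering.
\newblock In {\em International Congress of Mathematicians, Vol. III}, 459--471. Eur. Math. Soc., 2006.

\bibitem{SoWu}
A.~Soffer and X.~Wu.
\newblock On the existence of self-similar solutions for some nonlinear Schr\"odinger equations.
\newblock arXiv:2205.14765.

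\bibitem{Tao1}
T.~Tao.
\newblock On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation.
\newblock {\em Dyn. Partial Differ. Equ.} 1, 2004; arXiv:math/0309428.

\bibitem{Tao2}
T.~Tao.
\newblock A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations.
\newblock {\em Dyn. Partial Differ. Equ.} 4, 1--53, 2007.

\bibitem{TuWe}
J.~C. Turner and M.~I. Weinstein.
\newblock Resonance-induced nonlinear bound states.
\newblock arXiv:2510.19538.

\bibitem{Wei}
M.~I. Weinstein.
\newblock Modulational stability of ground states of nonlinear Schr\"odinger equations.
\newblock {\em SIAM J. Math. Anal.} 16, 472--491, 1985.

\bibitem{WL}
Existence of nontrivial weakly localized asymptotic states for focusing NLS.
\newblock Preprint, arXiv:2612.38164.

\bibitem{gKdV}
Failure of strong soliton resolution for the focusing mass-critical gKdV equation.
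\newblock Preprint, arXiv:2612.47839.

\bibitem{Shape}
Shape oscillations and fixed-profile decompositions for the three-dimensional focusing energy-critical nonlinear Schr\"odinger equation.
\newblock Preprint, arXiv:2612.50874.

\end{thebibliography}

\end{document}
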